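\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nef}{Nef}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{quest}[subsection]{Question}

\title{On the dynamical rank of groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorems of Dinh--Sibony and Zhang on commutative and solvable groups of
automorphisms to pseudo-automorphisms, and to all birational transformations of non-uniruled
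varieties. In dimension $n$ the dynamical rank of such a group is at most $n-1$. A non-uniruled
variety of dimension $n\ge 3$ on which a commutative group attains this bound is birational to a
finite quotient of an abelian variety. The main step holds on every variety: up to finite index,
all the dynamical degrees on a solvable group of birational transformations are computed by $n$
characters.
\end{abstract}

\maketitle

\section{Introduction}

Varieties in this paper are projective and defined over $\C$. A dominant rational self-map $g$ of
a variety $X$ of dimension $n\ge 1$ has dynamical degrees $\lambda_0(g),\dots,\lambda_n(g)$, which
measure the growth of the degrees of its iterates.Dinh and Sibony \cite{DS04} proved that if $\Z^r$ acts on $X$ by automorphisms, and every
non-trivial element has $\lambda_1>1$, then $r\le n-1$. Zhang \cite{Z09} extended this to solvable
groups, proving a conjecture of Keum, Oguiso and Zhang \cite{KOZ}.
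Both proofs multiply nef eigenclasses in the cohomology ring. This cannot be done for birational
maps, even if they are isomorphisms in codimension one: the eigenclasses are then only movable,
and the cup product is not preserved.
The birational version of the bound is known for surfaces \cite{Cantat}\cite{BC} and for
hyperk\"ahler manifolds \cite{KOZ}, where the group preserves a hyperbolic quadratic form.
As far as we know it has remained open in general, for instance for Calabi--Yau manifolds.
We prove:

\begin{thm}\label{t-rank}
Let $X$ be a variety of dimension $n$ and $G\subseteq \Bir(X)$ a virtually solvable group.
Assume that either $X$ is not uniruled, or $X$ is normal and $\Q$-factorial and $G$ consists of
pseudo-automorphisms. Then $G$ has a subgroup $G'$ of index at most $n!$ such that
$$
N=\{g\in G' \mid \lambda_1(g)=1\}
$$
is a normal subgroup of $G'$, and $G'/N\simeq \Z^r$ with $r\le n-1$. If $G$ is abelian, we can take
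$G'=G$.
\end{thm}

The number $r$ is the \emph{dynamical rank} of $G$. The bound is sharp: the units of a totally real
field of degree $n$ act on $E^n$ for any elliptic curve $E$. The proof is in
Section \ref{s-groups}.

On non-uniruled varieties, every extremal action comes from an abelian variety:

\begin{thm}\label{t-max}
Let $X$ be a non-uniruled variety of dimension $n\ge 3$, and let $G\simeq\Z^{n-1}$ be a subgroup of
$\Bir(X)$ with $\lambda_1(g)>1$ for all $g\neq 1$. Then $G$ acts by automorphisms on some normal
birational model of $X$. Moreover, after replacing $G$ with a subgroup of finite index, $X$ is
$G$-equivariantly birational to a finite quotient of an abelian variety.
\end{thm}

For groups of automorphisms the last assertion is a theorem of Zhang \cite{Z16}, which we use.
The new part is the regularisation, which is proved in Section \ref{s-max}.

Both theorems are deduced from a statement that needs no assumption on $X$. In particular it
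applies to the Cremona groups.

\begin{thm}\label{t-char}
Let $X$ be a variety of dimension $n$.

(1) Let $G\subseteq\Bir(X)$ be virtually solvable. Then there are a subgroup $G'$ of index at most
$n!$ and homomorphisms $\chi_1,\dots,\chi_n\colon G'\to\R$ with $\sum\chi_i=0$ such that
$$
\log\lambda_k(g)=\max_{|I|=k}\ \sum_{i\in I}\chi_i(g)
$$
for all $g\in G'$ and all $0\le k\le n$. If $G$ is abelian, we can take $G'=G$.

(2) Let $M$ be a commutative monoid of dominant rational self-maps of $X$. Then there are
homomorphisms $\chi_1,\dots,\chi_n\colon M\to\R$ such that the same formula holds for all $g\in M$.
\end{thm}

Thus the ratios $\lambda_k/\lambda_{k-1}$, which Xie \cite{Xie} calls the cohomological Lyapunov
multipliers, behave like the absolute values of the diagonal entries in a group of triangular
matrices.

\begin{cor}\label{c-cremona}
Let $X$ be any variety of dimension $n$.

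(1) A virtually solvable subgroup of $\Bir(X)$ has a subgroup of index at most $n!$ whose
commutator subgroup consists of maps with $\lambda_1=1$.

(2) If $G\simeq \Z^n$ is a subgroup of $\Bir(X)$, then $\inf\{\lambda_1(g)\mid 1\neq g\in G\}=1$.
\end{cor}

To prove Theorem \ref{t-char} we keep only the mixed intersection numbers of the pullbacks of one
ample divisor, viewed as a function on $G^n$. Section \ref{s-forms} studies functions of this kind.
Its main result describes how the growth rates change when one of the arguments is replaced by an
eigenvector. This leaves only finitely many possible eigenvalues, so the Lie--Kolchin argument for
cones of \cite{KOZ} can be run although our cones have infinite dimension.

We do not prove that the image of $(\chi_1,\dots,\chi_n)$ is discrete for arbitrary birational
transformations of uniruled varieties. So the following is not answered here.

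\begin{quest}
Is the infimum in Corollary \ref{c-cremona} (2) always attained?
\end{quest}

\section{Preliminaries}

In a list of arguments, $x^{[k]}$ stands for $x$ repeated $k$ times. For the terminology of the
minimal model program see \cite{KM}.\\

\textbf{Dynamical degrees.}
Let $X$ be a variety of dimension $n$ and $H$ an ample divisor. A \emph{nef divisor over $X$} is a
nef $\R$-Cartier divisor on a variety with a birational morphism to $X$. Such divisors are added
and intersected after pulling back to a common model. They satisfy the Khovanskii--Teissier
inequality \cite[Section 1.6]{Laz}
\begin{equation}\label{e-KT}
(N_1\cdot N_2\cdot N_3\cdots N_n)^2\ge (N_1^2\cdot N_3\cdots N_n)(N_2^2\cdot N_3\cdots N_n).
\end{equation}
For a dominant rational self-map $g$, let $H_g$ be the pullback of $H$ to the graph of $g$ by the
second projection. It is a nef divisor over $X$ via the first projection. The projection formula
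gives
\begin{equation}\label{e-proj}
H_{g_1g}\cdots H_{g_ng}=(\deg g)\ H_{g_1}\cdots H_{g_n},
\end{equation}
where $\deg g$ is the topological degree. We put
$$
\deg_k(g)=H_g^k\cdot H^{n-k},\qquad \lambda_k(g)=\lim_{m\to\infty}\deg_k(g^m)^{1/m}.
$$
The limits exist, do not depend on $H$, and are invariant under birational conjugation
\cite{DS05}\cite{Dang}.\\

\textbf{Pseudo-automorphisms.}
Let $Y$ be normal and $\Q$-factorial. We write $N^1(Y)$ for the real space of numerical classes of
divisors, and $\Mov(Y)$ for the closure of the movable cone. A \emph{pseudo-automorphism} of $Y$ is
a birational self-map which is an isomorphism in codimension one. For such a map, $g^*D$ denotes
the birational transform of $D$ under $g^{-1}$. The next lemma is standard.

\begin{lem}\label{l-psaut}
Pseudo-automorphisms act linearly on $N^1(Y)$, preserving $\Mov(Y)$ and the volume function.
The ratio $\|g^*\|/\deg_1(g)$ lies between two positive constants independent of $g$, so
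$\lambda_1(g)$ is the spectral radius of $g^*$. Moreover, there is $\epsilon>0$ such that no
pseudo-automorphism satisfies $1<\lambda_1(g)<1+\epsilon$.
\end{lem}
\begin{proof}
By the negativity lemma $g^*$ respects numerical equivalence. It preserves spaces of sections,
hence the volume, the movable cone and the pseudo-effective cone. We have
$\deg_1(g)=g^*H\cdot H^{n-1}$, and on the pseudo-effective cone the function
$D\mapsto D\cdot H^{n-1}$ is comparable to the norm. Choose $c$ so that $cH\pm D$ are
pseudo-effective whenever $\|D\|\le 1$. Then so are $cg^*H\pm g^*D$, and this gives the comparison
of $\|g^*\|$ with $\deg_1(g)$.

The classes of integral Weil divisors form a lattice in $N^1(Y)$, because they are rational and
form a quotient of the N\'eron--Severi group of a resolution. So $g^*$ is an integral matrix of
fixed size. Such matrices with spectral radius at most $2$ have only finitely many characteristic
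polynomials, which proves the last claim.
\end{proof}

\textbf{Quasi-minimal models.}
A \emph{quasi-minimal model} is a $\Q$-factorial terminal variety $Y$ with $K_Y\in\Mov(Y)$.
Using \cite{BCHM}, Prokhorov and Shramov \cite[Section 4]{PS} showed that every non-uniruled
variety is birational to a quasi-minimal model, and that every birational self-map of a
quasi-minimal model is a pseudo-automorphism.

\section{Khovanskii--Teissier forms}\label{s-forms}

For a set $S$, let $C(S)$ be the cone of finite formal sums of elements of $S$ with non-negative
real coefficients. A \emph{KT form} of degree $d\ge 0$ on $S$ is a symmetric function
$f\colon S^d\to\R_{\ge 0}$ whose multilinear extension satisfies
$$
f(u,v,y)^2\ge f(u,u,y)f(v,v,y)
$$
for all $u,v\in C(S)$ and $y\in C(S)^{d-2}$. There is no inequality to check if $d\le 1$.
By \eqref{e-KT}, the intersection product is a KT form on the nef divisors over a variety.
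The following operations produce KT forms from KT forms:

$\bullet$ fixing one argument in $C(S)$,

$\bullet$ pulling back along a map $S'\to C(S)$, and

$\bullet$ taking pointwise limits.\\

\textbf{Exchange inequalities.}
KT forms are modelled on the Lorentzian polynomials of Br\"and\'en and Huh \cite{BrH}. For
Lorentzian polynomials, inequalities like the next two are known \cite{BrH}\cite{BHKL}. The proof
of the second one is a quantitative version of the local exchange argument for valuated matroids
(cf. \cite{DW}\cite{Murota}).

\begin{lem}\label{l-four}
If $q$ is a KT form of degree $2$ and $a,b,a',b'\in C(S)$, then
$$
q(a,b)q(a',b')\le 2\,q(a,a')q(b,b')+2\,q(a,b')q(b,a').
$$
\end{lem}
\begin{proof}
For $s,t>0$ put $u=sa+s^{-1}b$ and $v=ta'+t^{-1}b'$. Then $q(u,u)\ge 2q(a,b)$ and
$q(v,v)\ge 2q(a',b')$. Hence $2\sqrt{q(a,b)q(a',b')}$ is at most
$$
q(u,v)=st\,q(a,a')+\frac{1}{st}\,q(b,b')+\frac st\,q(a,b')+\frac ts\,q(b,a').
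$$
The numbers $st$ and $s/t$ can be chosen independently. Taking the infimum over them gives
$$
\sqrt{q(a,b)q(a',b')}\le\sqrt{q(a,a')q(b,b')}+\sqrt{q(a,b')q(b,a')},
$$
and the lemma follows by squaring.
\end{proof}

\begin{lem}\label{l-exchange}
Let $f$ be a KT form of degree $d\ge1$, and let $x_1,\dots,x_d,u\in C(S)$ and $y\in C(S)^{d-1}$.
Then
$$
f(x_1,\dots,x_d)f(u,y)\le 4^{d-1}\max_i\, f(x_1,\dots,x_{i-1},u,x_{i+1},\dots,x_d)f(x_i,y).
$$
In particular, for any $x\in C(S)$,
\begin{equation}\label{e-siu}
f(x^{[d]})f(u,y)\le 4^{d-1}f(u,x^{[d-1]})f(x,y).
\end{equation}
\end{lem}
\begin{proof}
We can assume $f\neq0$, so $f(h^{[d]})>0$ for some $h\in C(S)$. By adding $\epsilon h$ to every
argument and letting $\epsilon\to0$ at the end, we can assume that all values of $f$ below are
positive. Both sides of the inequality are homogeneous of degree one in each $x_i$. So after
rescaling the $x_i$ we can assume that replacing any one $x_i$ by $u$ does not change
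$f(x_1,\dots,x_d)$.

For a proper subset $J$ of $\{1,\dots,d\}$ write $x_J=(x_j)_{j\in J}$. For a tuple $z$ of
$d-1-|J|$ entries of $y$ put
$$
R(J,z)=\frac{f(u,x_J,z)}{\max_{l\notin J}f(x_l,x_J,z)}.
$$
We need to show $R(\emptyset,y)\le 4^{d-1}$. By the rescaling, $R(J,z)=1$ if $|J|=d-1$.

Assume $|J|\le d-2$. Write $z=(z_1,z')$ and $q=f(\cdot,\cdot,x_J,z')$. Choose distinct
$i,j\notin J$ with $q(x_i,x_j)$ as large as possible. Then $q(x_i,x_j)$ is the denominator of both
$R(J\cup\{i\},z')$ and $R(J\cup\{j\},z')$. By Lemma \ref{l-four},
$$
q(u,z_1)q(x_i,x_j)\le 2\,q(u,x_i)q(z_1,x_j)+2\,q(u,x_j)q(z_1,x_i).
$$
Dividing by $q(x_i,x_j)\max_{l\notin J}q(x_l,z_1)$ we get
$$
R(J,z)\le 2R(J\cup\{i\},z')+2R(J\cup\{j\},z').
$$
The claim follows by descending induction on $|J|$.
\end{proof}

Inequality \eqref{e-siu} is a numerical form of Siu's inequality. It allows us to adjoin limit
points to $S$.

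\begin{lem}\label{l-limit}
Let $f$ be a KT form of degree $d\ge 1$ on $S$, and let $x\in S$ satisfy $f(x^{[d]})>0$. Let
$(u_\alpha)$ be a net in $C(S)$ with $f(u_\alpha,x^{[d-1]})$ bounded. Then, after passing to a
subnet, the limits
$$
\hat f(*^{[j]},y)=\lim_\alpha f(u_\alpha^{[j]},y),\qquad 0\le j\le d,\quad y\in S^{d-j},
$$
exist and define a KT form $\hat f$ on $S\sqcup\{*\}$.
\end{lem}
\begin{proof}
Use \eqref{e-siu} to replace the copies of $u_\alpha$ by $x$, one at a time. This shows that
$f(u_\alpha^{[j]},y)$ is bounded for fixed $j$ and $y$. Now apply Tychonoff's theorem.
\end{proof}

\textbf{Forms on groups and their derivatives.}
Let $\Gamma$ be a group. A \emph{$\Gamma$-form} of degree $d$ is a KT form $f$ on the set $\Gamma$
such that $f(1^{[d]})>0$ and
$$
f(x_1\gamma,\dots,x_d\gamma)=e^{\tau_f(\gamma)}f(x_1,\dots,x_d)
$$
for some homomorphism $\tau_f\colon\Gamma\to\R$. If $d=0$, then $f$ is a positive constant and
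$\tau_f=0$. All values of a $\Gamma$-form are positive: by \eqref{e-siu}, a positive value stays
positive when one argument is replaced by any $x\in\Gamma$.

A $\Gamma$-form $f'$ of degree $d-1$ is a \emph{derivative} of $f$ if there is a KT form $\hat f$ on
$\Gamma\sqcup\{*\}$ which extends $f$ and satisfies $\hat f(*,y)=f'(y)$ for $y\in\Gamma^{d-1}$.
We call $\chi=\tau_f-\tau_{f'}$ the \emph{character} of the derivative. Applying \eqref{e-siu} to
$\hat f$ with $u=*$, we find $c>0$ such that
\begin{equation}\label{e-lower}
f(x,y)\ge c\,e^{\chi(x)}f'(y)\qquad\text{for all } x\in\Gamma,\ y\in\Gamma^{d-1}.
\end{equation}

\textbf{Exponents.}
For a multiset $E$ of $d$ real numbers, let $s_k(E)$ be the sum of its $k$ largest members. We say
that $\gamma\in\Gamma$ \emph{has exponents} $E$ with respect to $f$ if
$$
\lim_{m\to\infty}\frac1m\log f\big((\gamma^m)^{[k]},1^{[d-k]}\big)=s_k(E)\qquad
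\text{for } 0\le k\le d.
$$
This determines $E$, and we write $E=E(f,\gamma)$. The next result resembles the product formula of
Dinh and Nguy\^en \cite{DN} for maps preserving a fibration, with a derivative in place of the
fibration.

\begin{thm}\label{t-product}
Let $f$ be a $\Gamma$-form of degree $d$ and $\gamma\in\Gamma$. Then $\gamma$ has exponents with
respect to $f$. If $f'$ is a derivative of $f$ with character $\chi$, then, as multisets,
$$
E(f,\gamma)=E(f',\gamma)\cup\{\chi(\gamma)\}.
$$
\end{thm}
\begin{proof}
Pulling back along $m\mapsto\gamma^m$, we can assume that $\Gamma=\Z$ and that $\gamma$ is the
positive generator. We identify a homomorphism $\Z\to\R$ with its value at $\gamma$, and drop
$\gamma$ from the notation. We write $[m]$ for $m$ viewed as an element of $C(\Z)$.

The cases $d=0,1$ are clear. So let $d\ge2$, and assume the theorem in smaller degree. Rescale so
that $f([0]^{[d]})=1$. For $m\ge 0$ put $\delta_k(m)=f([m]^{[k]},[0]^{[d-k]})$.

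\emph{Step 1.} We define the top exponent. Apply \eqref{e-siu} with $x=[m']$, $u=[m+m']$ and
$y=[0]^{[d-1]}$. After cancelling $e^{m'\tau_f}$ we get
$$
\delta_1(m+m')\le 4^{d-1}\delta_1(m)\delta_1(m').
$$
The positive numbers $\delta_k(m)$ are log-concave in $k$, so
$\delta_1(m)^d\ge\delta_d(m)=e^{m\tau_f}$. By Fekete's lemma,
$\ell=\lim\frac1m\log\delta_1(m)$ exists in $\R$, and the numbers $a_m=e^{-m\ell}\delta_1(m)$
satisfy
$$
a_m\ge 4^{1-d}\qquad\text{and}\qquad a_m^{1/m}\to1.
$$

\emph{Step 2.} We prove both assertions when $f'$ is a derivative with character $\chi=\ell$.
Define $\delta'_k(m)$ from $f'$ in the same way as $\delta_k(m)$, and put $\delta'_d(m)=0$. Let
$1\le k\le d$. By \eqref{e-lower},
$$
\delta_k(m)\ge c\max\{e^{m\ell}\delta'_{k-1}(m),\ \delta'_k(m)\}.
$$
Next apply Lemma \ref{l-exchange} to $\hat f$, with $(x_1,\dots,x_d)=([m]^{[k]},[0]^{[d-k]})$, $u=*$
and $y=[0]^{[d-1]}$. This gives a constant $c'$ with
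$$
\delta_k(m)\le c'\max\{\delta_1(m)\delta'_{k-1}(m),\ \delta'_k(m)\}.
$$
By induction $E'=E(f')$ exists. Therefore
$$
\lim\frac1m\log\delta_k(m)=\max\{\ell+s_{k-1}(E'),\ s_k(E')\}=s_k(E'\cup\{\ell\}),
$$
where $s_d(E')=-\infty$.

\emph{Step 3.} We construct a derivative with character $\ell$. If a derivative $f'$ is given, let
$S=\Z\sqcup\{*\}$ and let $\hat f$ be the corresponding extension. Otherwise let $S=\Z$ and
$\hat f=f$.

Put $A_j=\sum_{m=0}^{j-1}a_m$. Then $A_j\to\infty$. Moreover $a_j/A_j\to0$ along a subsequence,
since otherwise $A_j$ would grow exponentially. From now on $j$ runs through this subsequence.
Define
$$
u_j=\frac1{A_j}\sum_{m=0}^{j-1}e^{-m\ell}[m],\qquad
u_j^+=\frac1{A_j}\sum_{m=0}^{j-1}e^{-m\ell}[m+1].
$$
Then $f(u_j,[0]^{[d-1]})=1$ and $e^{-\ell}u_j^+-u_j=(e^{-j\ell}[j]-[0])/A_j$. For fixed
$y\in S^{d-1}$, inequality \eqref{e-siu} with $x=[0]$ gives
\begin{equation}\label{e-almost}
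\big|e^{-\ell}\hat f(u_j^+,y)-\hat f(u_j,y)\big|\le 4^{d-1}\,\frac{a_j+1}{A_j}\,\hat f([0],y)
\longrightarrow 0.
\end{equation}
By Lemma \ref{l-limit}, a subnet of the $u_j$ defines a KT form $\tilde f$ on $S\sqcup\{\circ\}$.

Let $f''$ be the restriction of $\tilde f(\circ,\cdot)$ to $\Z$. Then $f''([0]^{[d-1]})=1$. Write
$y+1$ for the tuple obtained by adding $1$ to each entry of $y$. Since
$f(u_j^+,y+1)=e^{\tau_f}f(u_j,y)$, it follows from \eqref{e-almost} that
$$
f''(y+1)=e^{\tau_f-\ell}f''(y).
$$
So $f''$ is a derivative of $f$ with character $\ell$. By Step 2, $E(f)$ exists and equals
$E(f'')\cup\{\ell\}$.

\emph{Step 4.} Now let $f'$ be any derivative, with character $\chi$. Let $h$ be the restriction of
$\tilde f(*,\circ,\cdot)$ to $\Z$. Using \eqref{e-almost} with $*$ as one entry of $y$, we get in the
same way
$$
h(y+1)=e^{\tau_{f'}-\ell}h(y).
$$

Suppose first that $h([0]^{[d-2]})>0$, so that $h$ is a $\Z$-form. The extension
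$\tilde f(*,\cdot)$ shows that $h$ is a derivative of $f'$ with character $\ell$. The extension
$\tilde f(\circ,\cdot)$ shows that $h$ is a derivative of $f''$ with character $\chi$. By induction,
$$
E(f)=E(f'')\cup\{\ell\}=E(h)\cup\{\chi,\ell\}=E(f')\cup\{\chi\}.
$$

Suppose instead that $h([0]^{[d-2]})=0$. Then $h=0$, by \eqref{e-siu} applied to $\tilde f$ with
$x=[0]$. For $y\in\Z^{d-2}$, the form $q=\tilde f(\cdot,\cdot,y)$ therefore has $q(*,\circ)=0$. So
Lemma \ref{l-four} gives
$$
f'([m],y)f''([m'],y)\le 2f'([m'],y)f''([m],y)
$$
for all $m,m'\in\Z$. In other words, changing one argument multiplies $f'/f''$ by at most $2$.
Hence $f'/f''$ is bounded on $\Z^{d-1}$. Its value at $[m]^{[d-1]}$ is a positive constant times
$e^{m(\ell-\chi)}$, so $\chi=\ell$. We are then done by Step 2.
\end{proof}

\section{Solvable groups and the dynamical rank}\label{s-groups}

Let $f$ be a $\Gamma$-form of degree $d\ge1$. Let $\cK$ be the closure of
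$\{f(u,\cdot)\mid u\in C(\Gamma)\}$ in the space of functions $\Gamma^{d-1}\to\R$, with the topology
of pointwise convergence. It is a convex cone. By \eqref{e-siu}, every $\varphi\in\cK$ satisfies
$$
0\le f(1^{[d]})\,\varphi(y)\le 4^{d-1}\varphi(1^{[d-1]})f(1,y).
$$
So $\cK_1=\{\varphi\in\cK\mid\varphi(1^{[d-1]})=1\}$ is compact and convex, and meets every ray of
$\cK$. The formula
$$
(\varphi\gamma)(y)=e^{\tau_f(\gamma)}\varphi(y\gamma^{-1})
$$
defines a continuous linear right action of $\Gamma$. It sends $f(u,\cdot)$ to $f(u\gamma,\cdot)$,
so it preserves $\cK$.

An \emph{eigenvector} of a subgroup $\Delta\subseteq\Gamma$ will mean a non-zero $\varphi\in\cK$ with
$\varphi\gamma=e^{\chi(\gamma)}\varphi$ for all $\gamma\in\Delta$. We call $\chi$ an
\emph{eigencharacter} of $\Delta$. By Lemma \ref{l-limit}, the restriction of such a $\varphi$ to
$\Delta$ is a derivative of $f|_\Delta$ with character $\chi$.

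\begin{lem}\label{l-eigen}
(1) Any subgroup $\Delta\subseteq\Gamma$ has at most $d$ eigencharacters.

(2) Any non-zero closed convex subcone of $\cK$ which is preserved by $\gamma\in\Gamma$ contains an
eigenvector of $\gamma$.
\end{lem}
\begin{proof}
(1) Suppose that $\chi_0,\dots,\chi_d$ are distinct eigencharacters. They map $\Delta$ onto a
subgroup of $\R^{d+1}$ which lies in none of the hyperplanes $\{t_i=t_j\}$, hence not in their
union. So the numbers $\chi_i(\gamma)$ are distinct for some $\gamma\in\Delta$. By Theorem
\ref{t-product} they all belong to $E(f,\gamma)$, which has only $d$ members.

(2) Apply the Schauder--Tychonoff fixed point theorem to the map
$\varphi\mapsto\varphi\gamma/(\varphi\gamma)(1^{[d-1]})$ on the intersection of the subcone with
$\cK_1$.
\end{proof}

\begin{lem}\label{l-extend}
Let $N$ be a normal subgroup of $\Delta\subseteq\Gamma$ with $\Delta/N$ finite or abelian. Let $\chi$
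be an eigencharacter of $N$ which is invariant under conjugation by $\Delta$. Then $\chi$ extends to
an eigencharacter of $\Delta$.
\end{lem}
\begin{proof}
Let $\cK_\chi\subseteq\cK$ be the subcone on which $N$ acts by $e^\chi$. It is non-zero, closed,
convex and preserved by $\Delta$.

If $\Delta/N$ is finite, then $H^2(\Delta/N,\R)=0$, so $\chi$ extends to a homomorphism
$\Delta\to\R$. For $0\neq\varphi\in\cK_\chi$, the sum
$\sum_{\gamma\in\Delta/N}e^{-\chi(\gamma)}\varphi\gamma$ is an eigenvector of $\Delta$.

Now assume $\Delta/N$ is abelian, and let $\gamma,\gamma'\in\Delta$. There is $c>0$ such that
$\varphi\gamma'\gamma=c\,\varphi\gamma\gamma'$ for all $\varphi\in\cK_\chi$. By Lemma
\ref{l-eigen} (2), $\gamma$ has an eigenvector $\varphi\in\cK_\chi$, say with eigenvalue $\lambda$.
Then $\varphi\gamma'^{\,j}$ is an eigenvector of $\gamma$ with eigenvalue $c^j\lambda$ for every $j$.
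So $c=1$ by Lemma \ref{l-eigen} (1).

Thus $\Delta$ acts on $\cK_\chi$ by commuting maps. Applying Lemma \ref{l-eigen} (2) successively
to cones of eigenvectors, we see that any finite subset of $\Delta$ has a common eigenvector in
$\cK_\chi$. The eigenvectors of a given element form a closed subset of the compact set
$\cK_\chi\cap\cK_1$. Hence all of $\Delta$ has a common eigenvector there.
\end{proof}

\begin{lem}\label{l-LK}
If $\Gamma$ is virtually solvable, then some subgroup of index at most $d$ has an eigenvector.
If $\Gamma$ is abelian, then $\Gamma$ has an eigenvector.
\end{lem}
\begin{proof}
The abelian case is Lemma \ref{l-extend} with $N=\{1\}$. In general we use induction along a
subnormal series of $\Gamma$ with finite or abelian quotients. So let $N$ be normal in $\Delta$
with $\Delta/N$ finite or abelian, and assume that a subgroup of finite index in $N$ has an
eigencharacter $\chi$. We need a subgroup of $\Delta$ of index at most $d$ with an eigenvector.

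Consider all eigencharacters of subgroups of finite index in $N$. Call two of them equivalent if
they agree on a subgroup of finite index. As $\R$ is torsion-free, they then agree wherever both
are defined. There are at most $d$ classes, by Lemma \ref{l-eigen} (1) applied to an intersection
of domains. The group $\Delta$ permutes the classes by conjugation. Let $\Delta'$ be the stabiliser
of the class of $\chi$, which has index at most $d$, and put $N'=N\cap\Delta'$.

Choose a normal subgroup $N''$ of finite index in $N'$ inside the domain of $\chi$. Then
$\chi|_{N''}$ is invariant under $N'$. By Lemma \ref{l-extend} it extends to an eigencharacter
$\chi'$ of $N'$. Since $\chi'$ is equivalent to $\chi$, it is invariant under $\Delta'$. The group
$\Delta'/N'$ is finite or abelian, so Lemma \ref{l-extend} gives an eigenvector of $\Delta'$.
\end{proof}

\begin{proof}(of Theorem \ref{t-char})
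(1) By \eqref{e-KT} and \eqref{e-proj},
$$
f_n(g_1,\dots,g_n)=H_{g_1}\cdots H_{g_n}
$$
is a $G$-form of degree $n$ with $\tau_{f_n}=0$. By definition $\log\lambda_k(g)=s_k(E(f_n,g))$.

By Lemma \ref{l-LK}, the restriction of $f_n$ to a subgroup of index at most $n$ has a derivative
$f_{n-1}$. Let $\chi_1$ be its character. Apply the lemma again to $f_{n-1}$, and continue. We get a
subgroup $G'$ of index at most $n!$ and $G'$-forms $f_n,\dots,f_0$ such that $f_{n-i}$ is a
derivative of $f_{n-i+1}$ with character $\chi_i$. If $G$ is abelian, then $G'=G$. We have
$\sum\chi_i=\tau_{f_n}-\tau_{f_0}=0$, and Theorem \ref{t-product} gives
$$
E(f_n,g)=\{\chi_1(g),\dots,\chi_n(g)\}
$$
for all $g\in G'$. This is the required formula. For later use, note that applying \eqref{e-lower}
$n$ times gives $c>0$ such that
\begin{equation}\label{e-mixed}
H_{g_1}\cdots H_{g_n}\ge c\,e^{\chi_1(g_1)+\dots+\chi_n(g_n)}\qquad\text{for all } g_i\in G'.
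\end{equation}

(2) Let $\Gamma$ be the group of fractions of $M$. Any $\gamma_1,\dots,\gamma_n\in\Gamma$ can be
written as $\gamma_i=g_i/g$ with $g,g_i\in M$. Put
$$
f_n(\gamma_1,\dots,\gamma_n)=(H_{g_1}\cdots H_{g_n})/\deg g.
$$
By \eqref{e-proj} this does not depend on the choices, and it is a $\Gamma$-form. Now argue as
in (1).
\end{proof}

\begin{proof}(of Corollary \ref{c-cremona})
Put $\chi=(\chi_1,\dots,\chi_n)$. It maps $G'$ to the hyperplane
$\Pi=\{\sum t_i=0\}\subset\R^n$, and $\log\lambda_1=\max\chi_i$. So $\lambda_1(g)=1$ if and only if
$\chi(g)=0$, which proves (1). For (2), note that a homomorphism $\Z^n\to\Pi\simeq\R^{n-1}$ takes
arbitrarily small values on non-zero elements.
\end{proof}

\begin{proof}(of Theorem \ref{t-rank})
If $X$ is not uniruled, replace it with a quasi-minimal model. So in both cases $X$ is
$\Q$-factorial and $G$ consists of pseudo-automorphisms. As we just saw, $N$ is the kernel of
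$\chi\colon G'\to\Pi$. By Lemma \ref{l-psaut}, $\max\chi_i(g)\ge\log(1+\epsilon)$ for all
$g\in G'\setminus N$. Therefore $\chi(G')$ is a discrete subgroup of $\Pi$, so it is free abelian of
rank at most $n-1$.
\end{proof}

\section{Groups of maximal rank}\label{s-max}

We first show that a non-trivial canonical class gives rise to a derivative. Here $P_\sigma$
denotes the positive part of Nakayama's decomposition \cite[Chapter III]{Nak}.

\begin{lem}\label{l-CY}
Let $Y$ be a quasi-minimal model of dimension $n$. Assume that some $g\in\Bir(Y)$ satisfies
$\lambda_k(g)\neq\lambda_{k-1}(g)$ for all $1\le k\le n$. Then $K_Y\equiv0$.
\end{lem}
\begin{proof}
Let $f(m_1,\dots,m_n)=H_{g^{m_1}}\cdots H_{g^{m_n}}$, which is a $\Z$-form. By assumption $0$ is not
an exponent of the generator. Define
$$
f'(m_1,\dots,m_{n-1})=P_\sigma(K_W)\cdot H_{g^{m_1}}\cdots H_{g^{m_{n-1}}},
$$
where $W\to Y$ is a resolution on which all the $g^{m_i}$ become morphisms.
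By \cite[Lemma 4.1 (1), (2)]{BH}, the divisors $P_\sigma(K_W)$ are compatible with pushdown, so $f'$
does not depend on $W$. They depend only on the variety $W$ and not on its morphism to $Y$, so $f'$
is invariant under translation. Since $Y$ is terminal and $K_Y\in\Mov(Y)$, the pushdown of
$P_\sigma(K_W)$ to $Y$ is $K_Y$ by \cite[Lemma 4.1 (2), (6)]{BH}. Hence
$f'(0,\dots,0)=K_Y\cdot H^{n-1}$. Assume $K_Y\not\equiv0$, so that this number is positive.

The class of $P_\sigma(K_W)$ lies in $\Mov(W)$. Resolving base loci, we see that it is a limit of
pushdowns of nef divisors over $W$. Letting $W$ resolve more and more powers of $g$, we find a
sequence $N_j$ of nef divisors over $Y$ such that
$$
N_j\cdot H_{g^{m_1}}\cdots H_{g^{m_{n-1}}}\longrightarrow f'(m_1,\dots,m_{n-1})
$$
for all $m_i\in\Z$. Apply Lemma \ref{l-limit} to the intersection product on nef divisors over
$Y$. It shows that $f'$ is a derivative of $f$ with character $0$. This contradicts Theorem
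\ref{t-product}.
\end{proof}

Let $Y$ be $\Q$-factorial and terminal with $K_Y\equiv 0$. For a $\Q$-factorial variety $Y'$
isomorphic to $Y$ in codimension one, we identify $N^1(Y')$ with $N^1(Y)$ and call $Y'$ a
\emph{small modification} of $Y$. We will use the following consequence of \cite{BCHM}:\\

$(*)$ every big class has a neighbourhood $U$ in $N^1(Y)$ such that $U\cap\Mov(Y)$ is covered by the
nef cones of finitely many small modifications of $Y$.\\

Indeed, after scaling, the classes near a big class are represented by the members of a polytope of
klt boundaries which contain a fixed general ample $\Q$-divisor. By \cite[Theorem 1.2 and Corollary
1.1.5]{BCHM}, finitely many birational contractions give log terminal models of all these pairs.
A log terminal model contracts no divisor if the class lies in $\Mov(Y)$.

The next lemma is a variant of the known fact that a movable class of square zero is nef
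(cf. \cite{Druel}).

\begin{lem}\label{l-nef}
Let $Z$ be a normal variety of dimension $n\ge 2$, and let $A\in N^1(Z)$ be ample. Let $L\in N^1(Z)$
be a limit of $\Q$-Cartier divisors $D_j$, each of which has a multiple moving without fixed
components. If $L^2\cdot A^{n-2}=0$, then $L$ is nef.
\end{lem}
\begin{proof}
The class $L^2$ is a limit of effective cycles. Hence $L^2\cdot B^{n-2}=0$ for a very ample divisor
$B$, because $A-\epsilon B$ is ample for small $\epsilon>0$.

Assume $L$ is not nef. Then there are a resolution $\pi\colon W\to Z$ and a smooth curve
$T\subset W$ with $\pi^*L\cdot T<0$. Fix a point $w\in T$ and put $z=\pi(w)$. An effective divisor
$F$ on $W$ of multiplicity $\mu$ along $T$ gives a non-zero section of
$\mathrm{Sym}^\mu N_{T/W}^\vee\otimes\mathcal O_T(F)$. So $F\cdot T\ge-b\mu$, where $b>0$ depends
only on $T\subset W$. Also, by Izumi's theorem \cite{Rees}, the valuation $\ord_w$ is bounded on
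$\mathcal O_{Z,z}$ by a constant multiple of the $\mathfrak m_z$-adic order. So there is $c>0$ with
the following property: if $j\gg0$ and $mD_j$ is Cartier, then every member of $|mD_j|$ has
$\mathfrak m_z$-adic order at least $cm$.

Take two such members without common components, and $n-2$ general members of $|B|$ through $z$.
They meet in a finite set. The intersection multiplicity at $z$ is at least the product of the
orders \cite[Theorem 14.9]{Mat}. Thus $D_j^2\cdot B^{n-2}\ge c^2$ for $j\gg0$, a contradiction.
\end{proof}

We also need two results from dynamics.

$\bullet$ (Dang--Favre \cite{DF}) If a dominant rational self-map $g$ of a normal variety satisfies
$\lambda_1(g)^2>\lambda_2(g)$, then $\deg_1(g^m)/\lambda_1(g)^m$ has a finite positive limit.

$\bullet$ (Zhang \cite{Z16}) Let $Z$ be a normal variety of dimension $n\ge3$ which is not rationally
connected. Let $G\simeq\Z^{n-1}$ act on $Z$ by automorphisms, with $\lambda_1(g)>1$ for all $g\ne1$.
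Then, after replacing $G$ with a subgroup of finite index, $Z$ is $G$-equivariantly birational to a
finite quotient of an abelian variety.

\begin{proof}(of Theorem \ref{t-max})
Let $Y$ be a quasi-minimal model of $X$. By the proof of Theorem \ref{t-rank},
$\chi=(\chi_1,\dots,\chi_n)$ embeds $G$ as a lattice of full rank in the hyperplane $\Pi$. So some
$g\in G$ has $\chi_i(g)\neq0$ for all $i$. By Theorem \ref{t-char} and Lemma \ref{l-CY},
$K_Y\equiv0$.

\emph{Step 1.} We find $L_1,\dots,L_n\in\Mov(Y)$ with $\sum L_i$ big and
$$
g^*L_i=e^{\chi_i(g)}L_i\qquad\text{for all } g\in G.
$$
Since $G$ is abelian, there is an invariant decomposition $N^1(Y)=\bigoplus V_\psi$, indexed by
homomorphisms $\psi\colon G\to\R$, such that all complex eigenvalues of $g^*$ on $V_\psi$ have
absolute value $e^{\psi(g)}$. If $V_\psi\neq0$, then $\psi\le\log\lambda_1=\max\chi_j$ on $G$, hence
on $G\otimes\R$. So $\psi$ lies in the convex hull of the $\chi_j$.

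Let $G_i$ be the set of $g\in G$ with $\chi_i(g)>\chi_j(g)$ for all $j\neq i$. It consists of the
lattice points of a non-empty open cone, so it generates $G$. Let $g\in G_i$. Then
$\lambda_1(g)=e^{\chi_i(g)}$ and $\lambda_1(g)^2>\lambda_2(g)$ by Theorem \ref{t-char}. By the
theorem of Dang and Favre and Lemma \ref{l-psaut}, the positive powers of $e^{-\chi_i(g)}g^*$ are
bounded. On $V_\psi$ with $\psi\neq\chi_i$ they tend to zero, since $\psi(g)<\chi_i(g)$. On
$V_{\chi_i}$ the eigenvalues have absolute value one, so the operator is semisimple there.
Therefore the operators $e^{-\chi_i(g)}g^*|_{V_{\chi_i}}$, for $g\in G$, form a group with compact
closure $T_i$.

Fix $g_i\in G_i$. Along a subsequence of $m$, the classes $e^{-m\chi_i(g_i)}(g_i^m)^*H$ converge, for
each $i$, to a class $M_i\in V_{\chi_i}\cap\Mov(Y)$. Their sum over $i$ is the pushdown of the nef
divisor $\sum_i e^{-m\chi_i(g_i)}H_{g_i^m}$ over $Y$. By \eqref{e-mixed}, the top self-intersection
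of this divisor is at least $c$. Pushdown does not decrease the volume, and the volume is
continuous. So $\sum M_i$ is big.

Let $L_i$ be the average of $M_i$ over $T_i$. It lies in $\Mov(Y)$ and has the required eigenvalues.
It also lies in the relative interior of the convex hull of the orbit $T_iM_i$. So
$L_i-\epsilon M_i\in\Mov(Y)$ for small $\epsilon>0$, and $\sum L_i$ is big.

\emph{Step 2.} For $x\in\R_{\ge0}^n$ put $L_x=\sum x_iL_i$. We show that
\begin{equation}\label{e-vol}
\vol(L_x)=a\,x_1\cdots x_n
\end{equation}
for a constant $a>0$. If $x_i=0$, choose $g\in G$ with $\chi_j(g)<0$ for all $j\neq i$. Then
$(g^m)^*L_x\to0$, and as the volume is invariant we get $\vol(L_x)=0$.

Fix $x_j>0$ for $j\neq i$, and view $\vol(L_x)$ as a function $v(x_i)$. For $x_i>0$ the class $L_x$
is big, so $v$ is $C^1$ on $(0,\infty)$ by \cite[Theorem A]{BFJ}. By $(*)$, this half-line is a
locally finite union of intervals on each of which $L_x$ is nef on a fixed small modification $Y'$.
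On such an interval
$$
v''=n(n-1)\,(L_i^2\cdot L_x^{n-2})_{Y'}\ge0,
$$
because $L_i\in\Mov(Y')$. So $v$ is convex with $v(0)=0$, and $v(x_i)/x_i$ is non-decreasing.

We conclude that $\vol(L_x)/(x_1\cdots x_n)$ is non-decreasing in each variable on $\R^n_{>0}$. It is
also homogeneous of degree zero, so it is constant. This proves \eqref{e-vol}.

\emph{Step 3.} We find a model on which $L_x$ is ample for all $x\in\R^n_{>0}$. By $(*)$, there are a
small modification $Y'$ and a non-empty open set $\Omega\subset\R^n_{>0}$ such that $L_x$ is nef on
$Y'$ for $x\in\Omega$. Replace $Y$ with $Y'$. Fix $x\in\Omega$ and put $P=L_x$. Differentiating
\eqref{e-vol} twice in $x_i$ gives $L_i^2\cdot P^{n-2}=0$.

Since $K_Y\equiv0$ and $P$ is nef and big, the base point free theorem \cite[Section 3.9]{BCHM} gives
a birational contraction $p\colon Y\to Z$ with $P=p^*A$ for an ample class $A$. The classes
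$P\pm\epsilon L_i$ are nef for small $\epsilon$, so $L_i$ is numerically trivial over $Z$. Write $P$ as
the sum of an ample class and an effective $\Q$-divisor $F$. For small $\epsilon>0$ the pair
$(Y,\epsilon F)$ is klt, and $-(K_Y+\epsilon F)$ is ample over $Z$. So the contraction theorem
\cite[Theorem 3.7]{KM} gives classes $\bar L_i\in N^1(Z)$ with $L_i=p^*\bar L_i$.

Let $D$ be a $\Q$-Cartier divisor on $Z$ with $D-\bar L_i$ ample. Then $p^*D$ is big and lies in
$\Mov(Y)$. By $(*)$ it is nef, hence semi-ample, on a small modification of $Y$. So a multiple of $D$
moves without fixed components. Since $\bar L_i^2\cdot A^{n-2}=0$, Lemma \ref{l-nef} shows that
$\bar L_i$ is nef. One positive combination of the $\bar L_i$ is ample, so all of them are.

\emph{Step 4.} Let $g\in G$. Then $g^*P=\sum e^{\chi_i(g)}x_iL_i=p^*A'$ for an ample class $A'$ on
$Z$. Take a resolution $\alpha\colon W\to Y$ such that $\beta=g\circ\alpha$ is a morphism. Since $P$
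and $g^*P$ are nef and $g$ is an isomorphism in codimension one, the negativity lemma gives
$$
(p\alpha)^*A'=\alpha^*g^*P=\beta^*P=(p\beta)^*A.
$$
So $p\alpha$ and $p\beta$ contract the same curves, and $g$ induces an automorphism of $Z$. This
proves the first assertion. As $Z$ is not uniruled, the second one follows from Zhang's theorem.
\end{proof}

\end{document}
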